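\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Renormalized Area]{Optimal Boundary Regularity and Rigidity for the Renormalized Area in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular the boundary at infinity of a minimal submanifold must be for its renormalized area to exist. Let $Y^m$ be a minimal submanifold of a Poincar\'e-Einstein space whose second fundamental form tends to zero at infinity. We prove that the area of $Y$ has a Graham-Witten expansion if and only if $\partial Y$ is of Sobolev class $H^{(m+1)/2}$. This extends Bishop's characterization of Weil-Petersson curves to every dimension and codimension. For even $m$ we also prove an Anderson-type inequality, with rigidity, for minimal submanifolds of hyperbolic space with small second fundamental form.
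\end{abstract}
\maketitle

\section{Introduction}
Let $(X^{n+1},g_+)$ be a Poincar\'e-Einstein space with smooth conformal infinity on $M=\partial X$, and let $r$ be a special defining function. Let $Y^m$, $2\le m\le n$, be a complete minimal submanifold and put $Y_\epsilon=Y\cap\{r>\epsilon\}$. Graham and Witten \cite{GW} showed that if $Y$ is sufficiently regular at infinity, then
\begin{equation}\label{GW}
\Area(Y_\epsilon)=\sum_{0\le 2j<m-1}c_j\,\epsilon^{2j+1-m}+
\begin{cases}A(Y)+o(1),&m\text{ even},\\ (L(Y)+o(1))\log\frac1\epsilon,&m\text{ odd}.\end{cases}
\end{equation}
The renormalized area $A(Y)$ and the anomaly $L(Y)$ do not depend on $r$. They give the universal terms of holographic entanglement entropy \cite{RT}.

For surfaces in $\HH^3$, Alexakis and Mazzeo \cite{AM} proved
\begin{equation}\label{AM}
A(Y)=-2\pi\chi(Y)-\frac12\int_Y|B|^2\,dA,
\end{equation}
where $B$ is the second fundamental form. The sign of the integrand has two consequences. The first is rigidity: $A(Y)\le-2\pi\chi(Y)$, with equality only for a plane, in parallel with Anderson's inequality for the renormalized volume \cite{An}. The second is that the renormalized area controls the boundary. Regularity results in this direction were proved in \cite{AM2}. Bishop \cite{Bi} then showed that a planar curve bounds a minimal surface of finite renormalized area exactly when it is a Weil-Petersson curve, that is, a chord-arc curve whose arclength parametrization lies in $H^{3/2}$.

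Tyrrell \cite{Ty} found the analogue of \eqref{AM} for hypersurfaces of 5-dimensional Poincar\'e-Einstein spaces and asked whether it leads to a rigidity theorem. Formulas in higher dimension and codimension are due to Case, Graham, Kuo, Tyrrell and Waldron \cite{CGKTW} and to Case, Khaitan, Lin, Tyrrell and Yuan \cite{CKLTY}. The latter paper also proves rigidity results when $\partial Y$ is umbilic. For $m\ge4$ the integrands have no sign, and in $\HH^5$ the renormalized area itself takes both signs \cite{AAB,PT}. Moreover, these papers assume that $Y$ has an asymptotic expansion, which is supplied by regularity theorems such as \cite{Lin,HJ,MK} when $\partial Y$ is smooth enough. As far as we know, the class of boundaries for which \eqref{GW} holds had not been identified for any $m>2$. In this paper we obtain higher-dimensional versions of both consequences of \eqref{AM}.

We call $Y$ \emph{asymptotically totally geodesic} if it is connected, noncompact and properly immersed, and $|B|\to0$ at infinity. By interior estimates, $|B|\to0$ whenever $Y$ is $C^1$ up to $M$ and transverse to $M$. This covers area-minimizing hypersurfaces of hyperbolic space with $C^1$ boundary \cite{HL}. The condition also holds for complete minimal submanifolds of hyperbolic space with $\int|B|^m<\infty$ \cite{dO}. By Lemma \ref{end} below, such a $Y$ is the interior of a compact manifold with boundary $\Sigma$, and the immersion has a continuous boundary map $F_0\colon\Sigma\to M$. We say that $\partial Y$ is \emph{of class $H^\tau$} if $F_0=f\circ\varphi$, where $\varphi$ is a continuous map to a closed smooth $(m-1)$-manifold $\Sigma'$ and $f\colon\Sigma'\to M$ is locally bi-Lipschitz and lies in $H^\tau$.

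\begin{theorem}[\textbf{Optimal Regularity for the Graham-Witten Expansion}]\label{main}
Let $Y^m$ be an asymptotically totally geodesic minimal submanifold of a Poincar\'e-Einstein space. The following are equivalent.
\begin{enumerate}
\item $\partial Y$ is of class $H^{(m+1)/2}$.
\item There are constants $c_j$ such that, as $\epsilon\to0$,
\[
\Area(Y_\epsilon)-\sum_{0\le2j<m-1}c_j\,\epsilon^{2j+1-m}=\begin{cases}O(1),&m\text{ even},\\O(\log\frac1\epsilon),&m\text{ odd}.\end{cases}
\]
\end{enumerate}
These conditions do not depend on $r$. When they hold, so does \eqref{GW}, and $A(Y)$, respectively $L(Y)$, does not depend on $r$.
\end{theorem}

In (2) the $c_j$ are arbitrary numbers and no differentiability of $\partial Y$ is assumed. Thus the growth of a single function of $\epsilon$ forces $(m+1)/2$ derivatives on the boundary. If $\partial Y$ is a $C^1$ submanifold, written as a normal graph over a smooth one, then (1) says that the graphing function lies in $H^{(m+1)/2}$ (Remark \ref{graph}). For $m=4$, every $C^{2,\alpha}$ boundary with $\alpha>\frac12$ is therefore admissible, while some $C^{2,1/2}$ boundaries are not. Tyrrell's formula holds on the whole admissible class.

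\begin{corollary}\label{GB}
Let $m=n=4$ and let $Y$ satisfy the conditions of Theorem \ref{main}. Then
\[
6A(Y)=8\pi^2\chi(Y)-\int_Y\Big(\frac{|W|^2}4-\frac{|E|^2}2+\frac{|B|^4}{24}\Big)dA-\lim_{\epsilon\to0}\int_{Y_\epsilon}\Big(\frac{\Delta^Y|B|^2}2+|B|^2\Big)dA,
\]
where $W$ and $E$ are the Weyl and trace-free Ricci tensors of $Y$. The first integral converges absolutely and the limit exists.
\end{corollary}

Our second theorem addresses the rigidity question in all even dimensions.

\begin{theorem}[\textbf{Rigidity of the Renormalized Area}]\label{rigid}
Let $m$ be even. There are $\delta,c>0$, depending only on $m$ and $n$, with the following property. Let $Y^m\subset\HH^{n+1}$ be a connected complete minimal submanifold whose closure in the ball is a smooth submanifold with boundary, transverse to the sphere. If $\sup_Y|B|\le\delta$, then
\[
(-1)^{m/2}\big(A(Y)-A(\HH^m)\big)\ge c\int_Y|B|^m\,dA .
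\]
In particular, $A(Y)=A(\HH^m)$ only if $Y$ is totally geodesic.
\end{theorem}

The sign agrees with Mezei's second variation formula \cite{Me}. The hypothesis is invariant under isometries and requires no bound on the norm of $\partial Y$ in $H^{(m+1)/2}$. It cannot be dropped when $4$ divides $m$, since the renormalized areas of catenoids are not bounded below \cite{PT}.

The paper is arranged as follows. Section \ref{prelim} views $Y$ as a flow of its level sets and sets up a calculus for the resulting curvature quantities. Section \ref{mainproof} states three intermediate theorems and deduces Theorem \ref{main} and Corollary \ref{GB}. These three theorems are proved in Sections \ref{S31}, \ref{S32} and \ref{S33}. Section \ref{Srigid} proves Theorem \ref{rigid}, and Section \ref{final} contains closing remarks.

\section{Preliminaries}\label{prelim}
Throughout, $k=\lceil m/2\rceil$. Near $M$ we have $g_+=r^{-2}(dr^2+g_r)$. As usual we take $g_r$ to have its Fefferman-Graham expansion \cite{Gr,CDLS}. Since $n\ge m$, this gives
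\begin{equation}\label{FG}
g_r=\gamma_r+O(r^{m-1/2}),\qquad\gamma_r\text{ a polynomial in }r^2,
\end{equation}
and the error keeps its order under $r\partial_r$ and derivatives along $M$. From now on we compute near $M$ with the metric $r^{-2}(dr^2+\gamma_r)$. We will see that this changes $\Area(Y_\epsilon)$ by a convergent quantity.

\begin{lemma}\label{end}
Let $Y$ be asymptotically totally geodesic and put $\rho=-\log r$. Then $|\nabla^Y\rho|\to1$ at infinity. Along any divergent sequence of points, intrinsic balls of fixed radius in $Y$ subconverge smoothly to balls in a vertical half-plane of the upper half-space. Moreover, $Y$ has a compactification with a continuous boundary map $F_0$.
\end{lemma}
\begin{proof}
The ambient Hessian of $\rho$ is $g_+-d\rho^2+O(r^2)$. Given $\kappa>0$, we can therefore choose $\rho_0$ so that $\rho''\ge1-\kappa-(\rho')^2$ along unit speed geodesics of $Y$ in $\{\rho\ge\rho_0\}$. A shortest geodesic from the compact set $\{\rho\le\rho_0\}$ to a point $p$ starts with $\rho'\ge0$ and has length at least $\rho(p)-\rho_0$. By comparison, $\liminf|\nabla^Y\rho|\ge\sqrt{1-\kappa}$.

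Since $B$ is bounded, interior estimates for the minimal surface system give smooth subconvergence. The limits are totally geodesic and tangent to $\partial_r$, hence vertical.

For small $r_0$, the flow of $\nabla^Yr/|\nabla^Yr|^2$ now identifies the end $Y\cap\{r\le r_0\}$ with $\Sigma\times(0,r_0]$, where $\Sigma$ is closed. The immersion takes the form $(x,r)\mapsto(F(x,r),r)$, and $V=\partial_rF$ is $\gamma_r$-normal to the slice $F(\cdot,r)$. We have $V\to0$, so $F(\cdot,r)$ converges to a continuous map $F_0$, with $|F(\cdot,r)-F_0|=o(r)$ uniformly.
\end{proof}

Let $h_r$ and $ds_r$ be the metric and measure induced by $\gamma_r$ on the slice, and put
\[
N=\sqrt{1+|V|^2},\qquad I(u)(r)=\int_\Sigma u(\cdot,r)\,ds_r .
\]
The metric of $Y$ is $r^{-2}(N^2dr^2+h_r)$, so $dA=Nr^{-m}dr\,ds_r$.

On $F^*TM$ we use the Levi-Civita connection of $\gamma_r$, with $\frac12\gamma_r^{-1}\partial_r\gamma_r$ added in the $r$ direction to make it metric. We project it to the tangent and normal bundles of the slices. Define the scale-invariant operators
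\[
D=r\nabla\ \text{ along the slices},\qquad\theta=r\nabla_r,\qquad\Delta=\operatorname{tr}D^2 .
\]
On functions, $\theta=r\partial_r$. Let $S$ be $r$ times the second fundamental form of the slice, and let $H=\operatorname{tr}S$. Put $V_0=V$ and $V_{j+1}=(\theta-2j-1)V_j$. We call the following tensors \emph{jets}:
\[
\begin{array}{lll}
D^aS,&\text{of \emph{order} }a+1,&\text{and \emph{height} }a+1;\\
D^aV_j,&\text{of \emph{order} }a+2j+1,&\text{and \emph{height} }a+j .
\end{array}
\]
The height counts derivatives. The order is the power of $r$ by which the jet would vanish if $F$ were smooth and even in $r$. In our setting, Lemma \ref{end} tells us only that every jet tends to zero uniformly as $r\to0$.

A \emph{coefficient}, always written $c$, is a tensor depending smoothly on the point $F$, the tangent plane of the slice, $r^2$ and $|V|^2$. A \emph{monomial} is a contraction, written $*$, of a coefficient with finitely many \emph{factors}. Each factor is a jet or the function $r$, which has order $1$ and height $0$. The order of a monomial is the sum of the orders of its factors. Its height is the largest of their heights.

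Let $\cO$ denote the tensors all of whose derivatives by $D$ and $\theta$ are $O(r^{m-1/2})$. Let $\cA^w_d$ consist of the sums of an element of $\cO$ and finitely many monomials, each having at least $d$ factors and order in $\{w,w+2,w+4,\dots\}$. We write $\cA^w=\cA^w_0$.

\begin{lemma}\label{calc}
The following rules hold.
\begin{enumerate}
\item We have $\theta(ds_r)=(-\ip VH+r^2c)\,ds_r$ and $(\theta-m)V+H\in\cA^3_2$.
\item We have $\theta c\in\cA^2_1$, and
\[
D\cA^w_d\subset\cA^{w+1}_d,\qquad(\theta-w)\cA^w_d\subset\cA^{w+2}_d,\qquad(\theta-w)I(\cA^w_d)\subset I(\cA^{w+2}_d).
\]
The operators $D$ and $\theta$ raise heights by at most one.
\item Let $w$ be the order of $D^aS$, respectively $D^aV_j$. Modulo $\cA^{w+2}_2$,
\[
(\theta-w)D^aS\equiv D^{a+2}V,\qquad(\theta-m-a)D^aV_{j+1}\equiv-\Delta D^aV_j .
\]
\item A jet $\alpha$ of order $w$ and height $\ell$ satisfies
\[
(\theta-b)(\theta-w)\alpha+\Delta\alpha\in\cA^{w+2}_2,
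\]
with right side of height at most $\ell+2$. Here $b=m+a$ if $\alpha=D^aV_j$, and $b=m+a+2$ if $\alpha=D^aS$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first formula in (1) is the first variation of area. For the second, let $\perp$ denote projection to the normal bundle of $Y$, so that $\partial_r^\perp=-V^\perp$. The mean curvature of $Y$ for $dr^2+\gamma_r$ is $r^{-1}(H+N^{-2}\theta V)^\perp$ plus terms containing $\partial_r\gamma_r=rc$. The conformal factor adds $mr^{-1}\partial_r^\perp$. By \eqref{FG}, minimality therefore reads
\begin{equation}\label{flow}
\theta V=N^2(mV-H)+r^2c*V+r^2c*V*V*V+\cO .
\end{equation}
The Codazzi, Gauss and Ricci equations of the tangent-normal splitting over $\Sigma\times(0,r_0]$ give, for any tensor $\alpha$,
\begin{align*}
(\theta-1)S&=D^2V+S*S*V+r^2c*S+r^2c*V+r^3c,\\
\Delta S&=D^2H+S*S*S+r^2c*S+r^3c,\\
[D,D]\alpha&=(S*S+r^2c)*\alpha,\\
(\theta-1)D\alpha-D\theta\alpha&=(S*V+r^2c)*D\alpha+(S*DV+r^2c*S+r^2c*V+r^3c)*\alpha .
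\end{align*}
The terms containing $r$ come from the curvature of $\gamma_r$ and from $\partial_r\gamma_r$. The chain rule gives
\begin{align*}
Dc&=rc+c*S+c*V*DV,\\
\theta c&=r^2c+rc*V+c*DV+c*\ip V{V+V_1}.
\end{align*}
Commuting $\theta$ with $D^a$ now gives the first formula of (3). It also gives $(\theta-w)D^aV_j\equiv D^aV_{j+1}$ modulo $\cA_2^{w+2}$. Then (2) follows from the Leibniz rule.

Next apply $\theta-1$ to \eqref{flow}. This gives $(\theta-m)V_1+\Delta V\in\cA^3_2$, of height at most $2$. Applying $\theta-3,\dots,\theta-2j-1$ and then $D^a$ gives the second formula of (3), and (4) for $D^aV_j$. For $D^aS$, use
\[
(\theta-m-a-2)D^{a+2}V\equiv-D^{a+2}H\equiv-\Delta D^aS .
\]
The bounds on heights follow because each differentiation adds at most one.
\end{proof}

We shrink $r_0$ so that $|\theta(ds_r)|\le\frac14ds_r$. Then $I(1)=O(r^{-1/4})$. In particular, elements of $\cO$ are integrable against $dA$, and the change of metric in \eqref{FG} alters $\Area(Y_\epsilon)$ by a convergent quantity.

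\section{Proof of Main Results}\label{mainproof}
Both conditions in Theorem \ref{main} will be compared with the condition
\begin{equation}\label{fin}
\int_{\{r\le r_0\}}|D^{k-1}V|^2\,dA<\infty .
\end{equation}

\begin{theorem}\label{T31}
Condition (2) of Theorem \ref{main} is equivalent to \eqref{fin}. If it holds, then:
\begin{enumerate}
\item[(a)] $\cA^w\subset L^{2k/\min(w,k)}(dA)$ for every $w\ge1$.
\item[(b)] For even $w$ with $0\le w\le2k$ and every scalar $\mu\in\cA^w$,
\[
I(\mu)=\sum_{w\le2j<2k}\mu_jr^{2j}+\cR(r),\qquad\cR=o(r^{m-1}).
\]
If $m$ is even, then also $\cR\in L^1(r^{-m}dr)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T32}
If \eqref{fin} holds, then the metrics $h_r$ are uniformly equivalent, and $F_0$ is locally bi-Lipschitz and lies in $H^{(m+1)/2}$.
\end{theorem}

\begin{theorem}\label{T33}
If $\partial Y$ is of class $H^{(m+1)/2}$, then \eqref{fin} holds.
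\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
For a fixed $r$, the three theorems give the equivalence of (1) and (2). Theorem \ref{T31}(b) with $\mu=N$ gives \eqref{GW}.

Suppose these conditions hold for $r$, and let $\hat r=re^\Upsilon$ be another special defining function. By Theorem \ref{T32}, the completion of the end in the compactified metric is $\Sigma\times[0,r_0]$. The flow lines defined by $\hat r$ converge uniformly in this completion. So the boundary map for $\hat r$ factors continuously through $F_0$, and (1) holds for $\hat r$.

To compare the constants we use Riesz regularization, as in \cite{Al}. Extend $r$ and $\hat r$ positively to the interior, and put $Z_r(z)=\int_Yr^z\,dA$ for $\operatorname{Re}z>m$. By \eqref{GW}, $Z_r$ continues meromorphically to $\operatorname{Re}z>0$. As $z\downarrow0$, we have $Z_r(z)\to A(Y)$ for even $m$ and $zZ_r(z)\to L(Y)$ for odd $m$. Now
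\[
Z_{\hat r}(z)-Z_r(z)=z\int_Yr^zu_z\,dA,\qquad u_z=(e^{z\Upsilon}-1)/z .
\]
The expansion of $\Upsilon$ is even in $r$ through order $n+1$ \cite[Lemma 2.2]{Gr}. So $u_z$ is a coefficient plus an error $O(r^{m-1/2})$, and the error contributes a bounded amount for small $z$. Apply Theorem \ref{T31}(b) to the coefficient times $N$. Its proof bounds $\mu_j$ and $\cR$ linearly by a fixed $C^i$ norm of the coefficient, so they depend holomorphically on $z$. Hence the continuation of $\int r^zu_z\,dA$ is $O(1)$ as $z\downarrow0$ if $m$ is even, and $O(1/z)$ if $m$ is odd. This proves that $A(Y)$ and $L(Y)$ are invariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GB}]
Here $k=2$. In orthonormal frames, the components of $B$ along the slices lie in $\cA^1$, and the mixed components lie in $\cA^2$. The remaining component is determined by minimality. Hence $u=|B|^2\in\cA^2$, and $B\in L^4$ by Theorem \ref{T31}(a). The Gauss equation gives $|W|+|E|\le C(|B|^2+r^2)$, so the first integral converges.

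The scalar curvature of $Y$ is $-12-u$. So, as in \cite{Ty}, the Chern-Gauss-Bonnet formula on $Y_\epsilon$ reads
\[
8\pi^2\chi(Y)=\int_{Y_\epsilon}\Big(\frac{|W|^2}4-\frac{|E|^2}2+\frac{|B|^4}{24}+6+u\Big)dA+\epsilon^{-3}I(\mu)(\epsilon).
\]
Here $\mu$ is a polynomial in the second fundamental form of $\partial Y_\epsilon\subset Y$ and the curvature of $\partial Y_\epsilon$. Up to sign and modulo $\cO$, these are $N^{-1}(h_r+\ip VS+r^2c)$ and $S*S+r^2c$. Thus $\mu\in\cA^0$. By Theorem \ref{T31}(b), the boundary term is a combination of $\epsilon^{-3}$ and $\epsilon^{-1}$, plus $o(1)$.

Likewise $I(Nu)=br^2+\cR$ for a constant $b$, so $\int_{Y_\epsilon}u\,dA=b/\epsilon+b'+o(1)$. Since $N^{-1}\theta u-2Nu\in\cA^4$, the divergence theorem gives
\[
\int_{Y_\epsilon}\Delta^Yu\,dA=-\epsilon^{-3}I(N^{-1}\theta u)(\epsilon)+o(1)=-2b/\epsilon+o(1).
\]
So the limit in the statement is $b'$. Comparing constant terms completes the proof.
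\end{proof}

\section{Proof of Theorem \ref{T31}}\label{S31}
\subsection{Outline of Approach}
The operator
\[
\Pi(\theta)=\theta(\theta-2)\cdots(\theta-2k+2)
\]
annihilates the terms of $I(N)$ that produce the divergences in \eqref{GW}. We show that $\Pi(\theta)I(N)$ is related to $I(|D^{k-1}V|^2)$ by an ordinary differential identity, up to terms with at least three factors. Hardy's inequality shows that those terms can be absorbed. None of the integrals is known in advance to converge, so we insert a weight. It switches off so slowly in $\log r$ that it does not disturb the sign of the main term.

\subsection{Proof}
Fix a small $\eta\in(0,1)$, to be chosen in terms of $m$. For $0<\epsilon\le1$ put
\begin{equation}\label{weight}
\omega=\big(1+(\epsilon/r)^\eta\big)^{-m/\eta},\qquad\sigma=\theta\log\omega\in(0,m).
\end{equation}
Then $\omega\le(r/\epsilon)^m$, and $\omega\uparrow1$ as $\epsilon\downarrow0$. From $\theta\sigma=-\eta\sigma(1-\sigma/m)$ we get, for $j\ge1$,
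\begin{equation}\label{slow}
\theta^j\omega=(\sigma^j+O(\eta\sigma))\,\omega,\qquad|\theta^j\omega|\le C_j\min\{(r/\epsilon)^m,(\epsilon/r)^\eta\}.
\end{equation}
The measure $d\nu=\omega r^{-m}dr\,ds_r$ on the end is finite. Let $\|\cdot\|_p$ denote the norm of $L^p(\nu)$. Constants below may depend on $Y$ but not on $\epsilon$.

We need two standard estimates for tensors $\alpha$ with bounded derivatives. The first is Hardy's inequality: if $p\ge2$ and $bp\ge m$, then
\begin{equation}\label{hardy}
\|\alpha\|_p^p\le C\|(\theta-b)\alpha\|_p^p+C .
\end{equation}
To see this, note that
\[
\theta\big(\omega r^{1-m}|\alpha|^pds_r\big)\ge\big(\tfrac34|\alpha|^p-p|\alpha|^{p-1}|(\theta-b)\alpha|\big)\,\omega r^{1-m}ds_r .
\]
Integrate against $dr/r$ and use Young's inequality. The additive constant is the boundary term at $r_0$. The same argument gives, for $b\ge m$ and $f=I(\mu)$ with $\mu$ a monomial,
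\begin{equation}\label{hardy1}
\int_0^{r_0}|f|\,\omega r^{-m}dr\le\int_0^{r_0}|(\theta-b)f|\,\omega r^{-m}dr+C .
\end{equation}
The second estimate is the interior $W^{2,2}$ estimate, summed over unit balls of $Y$, on each of which $\omega$ is comparable to a constant. If $\partial$ stands for $D$ or $\theta$, then
\begin{equation}\label{ell}
\|\partial\alpha\|_2+\|\partial^2\alpha\|_2\le C\big(\|(\theta-b)(\theta-w)\alpha+\Delta\alpha\|_2+\|\alpha\|_2+1\big).
\end{equation}

Write $w(\alpha)$ for the order of a jet $\alpha$. For $\ell\ge k+1$ define
\[
e_\ell=r^{2k}+\sum_{\text{height}(\alpha)\le\ell}|\alpha|^{2k/\min(w(\alpha),k)},\qquad e'=r^{2k}+\sum_{w(\alpha)<k}|\alpha|^{2k/w(\alpha)},
\]
and put $\cE_\ell=\int e_\ell\,d\nu$. A monomial of order $w$ and height at most $\ell$ is
\begin{equation}\label{point}
O\big(e_\ell^{\min(w,k)/2k}\big),\quad\text{and is }O\big((e')^{w/2k}\big)\text{ if all its jets have order }<k .
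\end{equation}
Call a function $u\ge0$ \emph{$\ell$-negligible} if for every $\kappa>0$ we have $\int u\,d\nu\le\kappa\cE_\ell+C_\kappa$. Examples are $r^{2k}$, the norm of an element of $\cO$, and any function that is $o(1)e_\ell$ as $r\to0$.

\begin{lemma}\label{low}
The function $e'$ is $\ell$-negligible. So is $|\mu|^2$, for every monomial $\mu$ of height at most $\ell$ having order at least $k$ and at least two factors.
\end{lemma}
\begin{proof}
Let $\alpha$ be a jet of order $w<k$ and put $p=2k/w$. Then $(\theta-w)\alpha\in\cA^{w+2}$ has height at most $k$. By \eqref{point}, its $p$th power is bounded by $Ce_\ell^{\min(w+2,k)/w}$ plus $O(r^{m-1/2})$. The exponent exceeds $1$ and $e_\ell\to0$, so this power is negligible. Now \eqref{hardy} proves the first claim. If $\mu$ contains a jet of order at least $k$, then $|\mu|^2=o(1)e_\ell$. Otherwise $|\mu|^2\le Ce'$.
\end{proof}

\begin{lemma}\label{coer}
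For every $\ell$ we have $\cE_\ell\le C_\ell\big(\|D^{k-1}V\|_2^2+1\big)$.
\end{lemma}
\begin{proof}
Let $\ell\ge k+2$. Every jet of height $\ell$ is obtained by applying a second order operator in $D$ and $\theta$ to a jet $\alpha$ of height $\ell-2$. Such an $\alpha$ has order at least $k$. Lemma \ref{calc}(4), \eqref{ell} and Lemma \ref{low} give $\cE_\ell\le C\cE_{\ell-1}+\frac12\cE_\ell+C$. By induction,
\[
\cE_\ell\le C_\ell(\cE+1),\qquad\text{where }\cE:=\cE_{k+1}.
\]
So negligibility does not depend on $\ell$.

Write $\alpha\preceq\beta$ if $\|\alpha\|_2^2\le C\|\beta\|_2^2+\kappa\cE+C_\kappa$ for every $\kappa>0$. For jets of order at least $k$, Lemma \ref{calc}(3) and \eqref{hardy} give
\[
D^aS\preceq D^{a+2}V,\qquad D^aV_{j+1}\preceq D^{a+2}V_j .
\]
For $a\ge k-1$, Lemma \ref{calc}(4) and \eqref{ell} give $D^{a+1}V\preceq D^aV$. Hence $\alpha\preceq D^{k-1}V$ for every jet $\alpha$ of order at least $k$. Sum over these jets, add $\int e'\,d\nu$, and absorb the term $\kappa\cE$.
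\end{proof}

A monomial of order $2k$ need not be bounded by $e_\ell$, since one factor may carry almost all of the order. The next lemma shows that this does not matter after integration over the slices.

\begin{lemma}\label{slice}
Let $\mu\in\cA^{2k}_d$ be a scalar. Then $\int_0^{r_0}|I(\mu)|\,\omega r^{-m}dr\le C(\cE+1)$. If $d\ge3$, this integral is at most $\kappa\cE+C_\kappa$ for every $\kappa>0$.
\end{lemma}
\begin{proof}
We may assume that $\mu$ is a monomial. Write $\mu=\ip\alpha Z$, where $\alpha$ is a factor of largest order $w$, and let $z$ be the order of $Z$. We use downward induction on $z$.

Suppose $z\ge k$. If all jets in $\mu$ have order less than $k$, then $|\mu|\le Ce'$. Otherwise $|\alpha|$ and $|Z|$ are both $O(e_\ell^{1/2})$ for some $\ell$. If $d\ge3$, then $|Z|^2$ is negligible by Lemma \ref{low}, and hence so is $|\mu|$. Both claims follow in this case.

Suppose $z<k$. Then $w>k$, so $\alpha$ is either $D\beta$ for a jet $\beta$, or $V_{j+1}$. In the first case, integration by parts on $\Sigma$ gives
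\[
I(\mu)=-I\big(\ip\beta{\operatorname{tr}DZ}\big).
\]
Here $\beta$ has order $w-1\ge k$ and $DZ\in\cA^{z+1}_{d-1}$. So each new monomial lies in $\cA^{2k}_d$ and has a larger value of $z$.

In the second case, Lemma \ref{calc} gives
\[
(\theta-m-z)I(\mu)\in I\big(-\ip{\Delta V_j}Z+\ip{\cA^w_2}Z+\ip\alpha{\cA^{z+2}_{d-1}}\big).
\]
The first term falls under the previous case. The monomials in the other two terms lie in $\cA^{2k}_d$ and have a larger value of $z$. Apply \eqref{hardy1} with $b=m+z$.
\end{proof}

We come to the main identity. Put $K_i=I(|D^iV|^2)$ and
\[
p(\theta)=\prod_{i=0}^{k-2}(\theta-2i-2m)(\theta-2i-m-1),\qquad q(\theta)=4^{k-1}\prod_{i=0}^{k-1}(\theta-m-2i).
\]

\begin{lemma}\label{ident}
We have $p(\theta)\Pi(\theta)I(N)-q(\theta)K_{k-1}\in I(\cA^{2k}_3)$.
\end{lemma}
\begin{proof}
We have $\theta N=N^{-1}\ip V{\theta V}$ and $N-1\in\cA_2^2$. By Lemma \ref{calc}(1), modulo $I(\cA^4_3)$,
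\[
\theta I(N)\equiv I\big(2\ip V{\theta V}-m|V|^2+r^2c\big)\equiv(\theta-m)K_0+I(r^2c).
\]
If $m=2$, then $r^2c\in\cO$. If $m>2$, then $k\ge2$ and $(\theta-2)I(r^2c)\in I(\cA^4_3)$. Put $\Pi_i=\prod_{j=i+1}^{k-1}(\theta-2j)$, so that $\Pi_{k-1}=1$. In both cases
\begin{equation}\label{start}
\Pi(\theta)I(N)\equiv(\theta-m)\Pi_0K_0\quad\bmod I(\cA^{2k}_3).
\end{equation}

Next let $\alpha=D^iV$, $w=i+1$, $b=m+i$ and $\alpha'=(\theta-w)\alpha$. Put $K'=I(\ip\alpha{\alpha'})$ and $K''=I(|\alpha'|^2)$. By Lemma \ref{calc}(4) and integration by parts on $\Sigma$, modulo $I(\cA^{2i+4}_3)$,
\begin{align*}
(\theta-2w)K_i&\equiv2K',\\
(\theta-w-b)K'&\equiv K''+K_{i+1},\\
(\theta-2b)K''&\equiv2I(\ip{D\alpha'}{D\alpha})\equiv(\theta-2w-2)K_{i+1}.
\end{align*}
Eliminating $K'$ and $K''$ gives
\[
(\theta-2i-2m)(\theta-2i-m-1)(\theta-2i-2)K_i\equiv4(\theta-2i-m-2)K_{i+1}.
\]
For $i\le k-2$ we apply $\Pi_{i+1}$ and obtain, modulo $I(\cA^{2k}_3)$,
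\[
(\theta-2i-2m)(\theta-2i-m-1)\Pi_iK_i\equiv4(\theta-2i-m-2)\Pi_{i+1}K_{i+1}.
\]
Combining these relations with \eqref{start} proves the lemma.
\end{proof}

\emph{Finite energy gives the expansion.} Assume \eqref{fin}. By Lemma \ref{coer}, each $\cE_\ell$ is bounded as $\epsilon\to0$. So $e_\ell\in L^1(dA)$, and (a) follows from \eqref{point}. Lemma \ref{slice} gives $I(\cA^{2k})\subset L^1(r^{-m}dr)$.

If $w=2k$ in (b), then $I(\mu)$ and $\theta I(\mu)$ both lie in this space, so $I(\mu)=o(r^{m-1})$. If $w<2k$, then
\[
g:=\prod_{w\le2j<2k}(\theta-2j)\,I(\mu)\in L^1(r^{-m}dr).
\]
Solving this equation, $I(\mu)$ is a linear combination of the functions
\[
r^{2j}\quad\text{and}\quad r^{2j}\int_0^rg(t)\,t^{-2j-1}dt,\qquad w\le2j<2k .
\]
The latter are $o(r^{m-1})$ because $2j\le m-1$. If $m$ is even, then $2j\le m-2$ and they lie in $L^1(r^{-m}dr)$ by Fubini's theorem. This proves (b). Taking $\mu=N$ gives condition (2).

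\emph{The expansion gives finite energy.} Define
\[
J(\epsilon)=(-1)^k\int_0^{r_0}\big(p(\theta)\Pi(\theta)I(N)\big)\,\omega r^{-m}dr .
\]
In an integral against $\omega r^{-m}dr$, integration by parts replaces $\theta$ by $m-1-\theta$ acting on $\omega$. The boundary terms vanish at $0$ and are bounded at $r_0$. All roots of $q$ are at least $m$. So by \eqref{slow} we can fix $\eta$ such that
\[
(-1)^kq(m-1-\theta)\,\omega=\big((-1)^kq(m-1-\sigma)+O(\eta)\big)\,\omega\ge\tfrac12\omega .
\]
Lemmas \ref{ident}, \ref{slice} and \ref{coer} then give
\begin{equation}\label{lower}
J(\epsilon)\ge\tfrac12\|D^{k-1}V\|_2^2-\kappa\cE-C_\kappa\ge C^{-1}\cE-C
\end{equation}
for small $\kappa$.

Assume (2), and let $R(t)=\int_t^{r_0}I(N)r^{-m}dr-\sum c_jt^{2j+1-m}$. Then $I(N)+r^{m-1}\theta R$ is annihilated by $\Pi(\theta)$. With $\tilde p(t)=(p\Pi)(m-1-t)$, integration by parts gives
\[
J(\epsilon)=(-1)^k\int_0^{r_0}R\cdot\theta\tilde p(\theta)\omega\,\frac{dr}r+O(1).
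\]
If $m$ is even, then $R$ is bounded, so $J$ is bounded by \eqref{slow}. By \eqref{lower}, $\cE$ is bounded.

If $m$ is odd, then $\Pi(m-1)=0$, so $\tilde p(t)=t\,p_1(t)$ for a polynomial $p_1$. Since $\theta\omega=-\epsilon\partial_\epsilon\omega$, we have
\[
J(\epsilon)=(-1)^{k+1}\epsilon\partial_\epsilon\Psi+O(1),\qquad\Psi(\epsilon)=\int_0^{r_0}R\cdot\theta p_1(\theta)\omega\,\frac{dr}r .
\]
By (2) and \eqref{slow}, $\Psi=O(\log\frac1\epsilon)$. So \eqref{lower} gives $\int_\epsilon^1\cE(t)\,dt/t=O(\log\frac1\epsilon)$. As $\cE(t)$ increases when $t$ decreases, $\cE$ is again bounded. In both cases \eqref{fin} follows by monotone convergence. \qed

\section{Proof of Theorem \ref{T32}}\label{S32}
\subsection{Outline of Approach}
We first show that the flow distorts lengths by a bounded factor along every flow line. We then estimate the coordinate derivatives of $F$ and identify $F_0$ as a trace.

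\subsection{Proof}
Let $\alpha$ be $V$ or $S$, and put $\mu=(\theta-1)(\theta-3)\cdots(\theta-2k+1)\alpha\in\cA^{2k+1}$. By Theorem \ref{T31}(a), $\mu$ and all its derivatives lie in $L^2(dA)$. Apply the Sobolev inequality on the unit balls centered along a flow line. Since $r$ varies by a bounded factor on each ball, we get
\[
\sup_x\int_0^{r_0}|\mu(x,r)|^2\,\frac{dr}r<\infty .
\]
For any tensor $\beta$ and any $b>0$,
\begin{equation}\label{ode}
|\beta(x,r)|\le(r/r_0)^b|\beta(x,r_0)|+\int_r^{r_0}(r/t)^b\,|(\theta-b)\beta(x,t)|\,\frac{dt}t .
\end{equation}
Using this $k$ times with Young's convolution inequality gives
\[
\sup_x\int_0^{r_0}(|V|^2+|S|^2)\,\frac{dr}r<\infty .
\]
Since $r\partial_rh_r=-2\ip VS+O(r^2)h_r$, the metrics $h_r$ are uniformly equivalent.

Let $x,x'\in\Sigma$ be at a small distance $t$. The slice $r=t$ has second fundamental form $o(1/t)$, so $|F(x,t)-F(x',t)|$ is comparable to $t$. As $|F(\cdot,t)-F_0|=o(t)$, the map $F_0$ is locally bi-Lipschitz.

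Embed $M$ in a Euclidean space, let $\partial$ denote derivatives in a chart of $\Sigma$, and put $U_j=r^j\partial^{j+1}F$. The measure $dA$ is now comparable to $r^{-m}dr\,dx$. We claim that $U_j$ is bounded and lies in $L^{2k/j}(dA)$ for $1\le j\le k$.

The Christoffel symbols of $h_r$ are affine in $\partial^2F$, with coefficients smooth in $(F,\partial F,r^2)$. So for a scalar $\mu$ and $l\ge1$, the derivative $r^l\partial^l\mu$ is a sum of bounded multiples of products
\begin{equation}\label{chain}
D^i\mu*r^a\,U_{j_1}*\dots*U_{j_s},\qquad i\ge1,\quad i+a+j_1+\dots+j_s=l .
\end{equation}
Since $\theta F=rV$, it follows that
\[
(\theta-j)U_j=r^{j+1}\partial^{j+1}V=O(|DV|)\,U_j+G_j .
\]
Here $G_j$ is a sum of bounded multiples of elements of $\cO$ and of products of jets, $r$ and $U_1,\dots,U_{j-1}$. If $U_i$ is given order $i$, each product has order at least $j$. By induction and H\"older's inequality, $G_j$ is bounded and lies in $L^{2k/j}$. As $DV\to0$, the bound \eqref{ode} holds for $U_j$ near $r=0$ with source $G_j$ and any exponent $b<j$. We choose $b>(m-1)j/2k$, which is possible since $2k\ge m$. Young's inequality proves the claim.

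Finally, let $\tilde F$ be the multiple of $(\theta-2)(\theta-4)\cdots(\theta-2k)F$ in which $F$ has coefficient $1$. Then
\[
\tilde F\in F+r\cA^1,\qquad\theta\tilde F\in r\cA^{2k+1}.
\]
By the claim, \eqref{chain} and Theorem \ref{T31}(a), both $r^{-1}\theta\tilde F$ and $r^k\partial^{k+1}\tilde F$ lie in $L^2(r^{-m}dr\,dx)$. Put $\tau=(m+1)/2<k+1$. Since $\tilde F(\cdot,r)\to F_0$, Hardy's inequality gives
\[
r^{-\tau}\Big(\|F_0-\tilde F(\cdot,r)\|_{L^2}+r^{k+1}\|\tilde F(\cdot,r)\|_{H^{k+1}}\Big)\in L^2(dr/r).
\]
By the $K$-method of real interpolation \cite{BL}, this says that $F_0$ lies in the space $(L^2,H^{k+1})_{\tau/(k+1),2}=H^\tau$ in each chart. \qed

\begin{remark}\label{graph}
Suppose that $F_0(\Sigma)$ is the normal graph of a $C^1$ section $u_0$ over a smooth closed submanifold. If $u_0\in H^{(m+1)/2}$, then the graph map serves as $f$, so (1) holds.

Conversely, assume (1). The slices lie within $o(r)$ of $F_0(\Sigma)$ and are flat at scale $r$, so their tangent planes converge to those of the graph. Hence each sheet of the end is locally a graph $u(x,r)$, and $\partial_xu$ is a coefficient. In these coordinates $r\partial_x=c*D$ and $r\partial_r=\theta+c*V*D$ on scalars. These operators obey the rules of Lemma \ref{calc}(2). So $r^k\partial_x^{k+1}u\in\cA^k$ and $\partial_ru\in\cA^1$. The last paragraph of the proof then applies to $u$ and gives $u_0\in H^{(m+1)/2}$.
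\end{remark}

\section{Proof of Theorem \ref{T33}}\label{S33}
\subsection{Outline of Approach}
We smooth the boundary at scale $r$ and insert the result into the formal solution of Graham and Witten. This produces a submanifold $\tilde Y$ that satisfies \eqref{fin} and has mean curvature in $L^2$. We then write $Y$ as a graph over $\tilde Y$ and show that the graphing section lies in $L^2$.

\subsection{Proof}
Let $F_0=f\circ\varphi$ as in the definition, with $M$ embedded in a Euclidean space. Let $\Lambda\ge0$ be the Laplacian of a metric on $\Sigma'$. Choose $\psi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put $f^r=\psi(r^2\Lambda)f$. Lebesgue spaces on $\Sigma'\times(0,r_0]$ refer to the measure $r^{-m}dr\,dx$. In charts, define
\[
U_j=r^j\partial^{j+1}f^r\quad(j\ge1),\qquad G_{a,b}=r^{a-1}\partial^a\theta^bf^r\quad(a\ge0,\ b\ge1).
\]
For $b\ge1$ and $\lambda>0$,
\[
\int_0^\infty|r^{a-1}\lambda^a\theta^b\psi(r^2\lambda^2)|^2r^{-m}dr=C\lambda^{m+1}.
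\]
So the spectral theorem and $f\in H^{(m+1)/2}$ give $G_{a,b}\in L^2$. By the Sobolev inequality on unit balls of $r^{-2}(dr^2+dx^2)$, each $G_{a,b}$ also tends to zero uniformly. Since $(\theta-j)U_j=G_{j+1,1}$, the bound \eqref{ode} gives
\begin{equation}\label{UG}
U_j\to0,\quad U_j\in L^{2k/\min(j,k)},\qquad G_{a,b}\to0,\quad G_{a,b}\in L^2 .
\end{equation}
In particular $|f-f^r|=o(r)$. We compose $f^r$ with the nearest point projection onto $M$. By the chain rule, these properties persist. For $|x'-x|=r$ we have
\[
f(x')-f(x)=\partial f^r(x)(x'-x)+o(r).
\]
As $f$ is locally bi-Lipschitz, $\partial f^r$ is bounded and uniformly injective for small $r$.

\emph{The approximate solution.} We recall the formal construction of \cite{GW}; see also \cite{GR}. For a smooth immersion $g\colon\Sigma'\to M$ there are normal fields $Z_j[g]$ such that the submanifold parametrized by $(\Phi[g](x,r),r)$, where
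\[
\Phi[g](x,r)=\exp^{\gamma_0}_{g(x)}\sum_{1\le j\le m/2}r^{2j}Z_j[g](x),
\]
has mean curvature $O(r^m)$ for $r^{-2}(dr^2+\gamma_r)$, together with all covariant derivatives. Indeed, adding $r^{2j}Z$ changes the leading error in \eqref{flow} by $2j(2j-1-m)r^{2j-1}Z$, and this factor is nonzero for $2j\le m$. The same recursion shows that $r^{2j-1}Z_j[g]$ is a polynomial without constant term in $r$ and the quantities $r^i\partial^{i+1}g$, $i\ge1$. Its coefficients are smooth in $(g,\partial g)$.

Let $\tilde Y$ be parametrized by $(x,r)\mapsto(\Phi[f^r](x,r),r)$. By \eqref{UG}, it is immersed for small $r$, and its metric is comparable to $r^{-2}(dr^2+dx^2)$. Its balls of fixed radius subconverge smoothly to balls in vertical half-planes.

Let $Q$ be a component, in scale-invariant frames, of a covariant derivative of any order $\ge0$ of the mean curvature of $\tilde Y$, or of the tensor $D^{k-1}V$ of $\tilde Y$. We claim that $Q\in L^2$.

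After rescaling by $1/r$, we see that $Q$ is a smooth function of $(f^r,\partial f^r)$, of $r\ge0$, and of finitely many $U_j$ and $G_{a,b}$. The pair $(f^r,\partial f^r)$ ranges over a compact set. Set $G=0$ and $U_j=r^jP_j$ with $P_j$ fixed. Then this function equals the corresponding quantity for $\Phi[g]$, where $g$ is a fixed smooth immersion with $\partial^{j+1}g(x)=P_j$. That quantity is $O(r^k)$, because $m\ge k$ and $V=O(r)$ with all tangential derivatives.

Give $r$ weight $1$ and $U_j$ weight $j$. Since the $P_j$ are arbitrary, the Taylor expansion of our function in $(r,U)$ at $G=0$ has no terms of weight less than $k$. Taylor's theorem yields
\[
|Q|\le C\Big(r^k+\sum_{j<k}|U_j|^{k/j}+\sum_{j\ge k}|U_j|+\sum|G_{a,b}|\Big),
\]
with finite sums. The claim follows from \eqref{UG}.

\emph{Writing $Y$ as a graph.} For $p=(x,r)$ in the end of $Y$, put $p'=(\varphi(x),r)\in\tilde Y$. The map $p\mapsto p'$ is continuous. The ambient distance between $p$ and $p'$ tends to zero, since both $F(x,r)$ and $\Phi[f^r](\varphi(x),r)$ are within $o(r)$ of $F_0(x)$. Let $\pi(p)$ be the point nearest to $p$ in the intrinsic unit ball of $\tilde Y$ about $p'$.

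Along a divergent sequence $p_i$, the unit ball of $Y$ about $p_i$ and the ball of radius $3$ in $\tilde Y$ about $p_i'$ subconverge smoothly to totally geodesic balls. The image of the first ball under $p\mapsto p'$ is connected and stays within ambient distance $1+o(1)$ of $p_i'$. It is therefore contained in the second ball, and the first limit is contained in the second.

It follows that near infinity $\pi$ is a local diffeomorphism, and $Y$ is the normal graph of a section $\xi$ of $\pi^*N\tilde Y$ that tends to zero with all derivatives. Also $(r\circ\pi)/r\to1$, so $\pi$ is proper over the region where $r$ is small. It is thus a finite covering there. We pull back the metric of $\tilde Y$, and the function $r$, by $\pi$.

\emph{The estimate for $\xi$.} The Jacobi operator of $\HH^m\subset\HH^{n+1}$ is the normal Laplacian minus $m$. Subtracting the mean curvatures of $Y$ and $\tilde Y$ therefore gives
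\begin{equation}\label{jac}
\Delta^{\tilde Y}\xi-m\xi=\mathcal L\xi+\zeta .
\end{equation}
Here $\mathcal L$ is a linear second order operator whose coefficients tend to zero with all derivatives. By the claim above and \eqref{FG}, $\zeta$ lies in $L^2$ with all derivatives.

Take $\omega$ from \eqref{weight}. We have $|\nabla\rho|=1+o(1)$ and $\Delta^{\tilde Y}\rho=m-1+o(1)$. Since $0<\sigma<m$ and $\theta\sigma\le0$,
\[
\Delta^{\tilde Y}\omega\le\big(\sigma^2-(m-1)\sigma+o(1)\big)\,\omega\le(m+o(1))\,\omega,
\]
uniformly in $\epsilon$. Pair \eqref{jac} with $\omega\xi$ and integrate by parts, also in the second order part of $\mathcal L$. This is legitimate because $\omega=O(r^m)$ and $\xi$ has bounded derivatives. We obtain
\[
\int\omega\Big(|\nabla\xi|^2+\frac m2|\xi|^2\Big)\le\int o(1)\,\omega\big(|\nabla\xi|^2+|\xi|^2\big)+\int\omega|\zeta||\xi|+C .
\]
Absorbing and letting $\epsilon\to0$ gives $\xi\in L^2$. By \eqref{jac} and interior estimates, all derivatives of $\xi$ lie in $L^2$.

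Finally, $|D^{k-1}V|$ is a uniformly Lipschitz function of the derivatives of the submanifold up to order $k$ in rescaled charts. So its value for $Y$ at $p$ differs from its value for $\tilde Y$ at $\pi(p)$ by at most $C\sum_{j\le k}|\nabla^j\xi|$. This proves \eqref{fin}. \qed

\section{Proof of Theorem \ref{rigid}}\label{Srigid}
\subsection{Outline of Approach}
We send a point of $\partial Y$ to infinity in the upper half-space. The slices then lie in Euclidean space, and the estimates of Section \ref{S31} hold on all of $Y$ with no additive constants. What remains is to check that the point at infinity contributes exactly $A(\HH^m)$.

\subsection{Proof}
Here $m=2k$. Use coordinates $(y,r)$ on the upper half-space, with $\infty\in\partial Y$, and let $\gamma_r$ be the Euclidean metric. The identities of Lemma \ref{calc} then contain no factors $r$ and no terms in $\cO$. Their coefficients are universal functions of $|V|^2$.

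\emph{Decay.} The smooth minimal submanifold $Y$ meets the boundary orthogonally. Its graphing functions have no odd terms in $r$ below order $m+1$ \cite{GW}. Let $P$ be the vertical half-plane through the origin that is tangent to $Y$ at $\infty$. By smoothness at $\infty$, the dilate $Y/\lambda$ is, on any fixed half-annulus, a graph over $P$ of size $O(1/\lambda)$ in $C^\infty$. With $R=\max(1,|(y,r)|)$, every jet $\alpha$ of order $w$ therefore satisfies
\begin{equation}\label{decay}
|\alpha|\le C(Y,\alpha)\,R^{-1}(r/R)^{\min(w,m)} .
\end{equation}

\emph{Smallness.} On $Y$ we have $\Hess(1/r)\ge(1-\delta)/r>0$ and $\inf(1/r)=0$. So $r$ has no critical point, and the flow of Section \ref{prelim} is defined for all $r\in(0,\infty)$. Let $T=\nabla^Y\rho$ and $\phi=1-|T|^2$. Then $\phi\to0$ at infinity. At a positive maximum of $\phi$,
\[
0=\Hess^Y\rho(T,T)\ge|T|^2\big(\phi-\delta\sqrt\phi\big).
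\]
Hence $\phi\le\delta^2$ everywhere. By the compactness argument of Lemma \ref{end}, the supremum of each jet over $Y$ tends to zero with $\delta$, uniformly in $Y$.

\emph{A formula for the renormalized area.} Let $\theta$ act on densities along the flow, and write $\Pi(\theta)(N\,ds_r)=\mu\,ds_r$. Then $\mu\in\cA^m_2$, and $\mu r^{-m}=O(R^{-m-2})$ by \eqref{decay}. We claim that
\begin{equation}\label{flat}
A(Y)-A(\HH^m)=\frac1{\Pi(m-1)}\int_0^\infty I(\mu)\,r^{-m}dr .
\end{equation}

Let $\chi_\lambda=\chi(|(y,r)|^2/\lambda^2)$, where $\chi$ has compact support and equals $1$ near $0$. This function is even under reflection in the boundary. So, by the argument in Section \ref{mainproof}, the finite parts of $\int_Y\chi_\lambda\,dA$ and $\int_Y(1-\chi_\lambda)\,dA$ do not depend on the special defining function. Their sum is $A(Y)$.

Dilate by $1/\lambda$. On the support of $1-\chi_1$, the submanifolds $Y/\lambda$ converge to $P$ smoothly in the closed ball. So the second finite part converges to that of $\int_P(1-\chi_1)\,dA$.

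The first finite part may be computed with the height function $r$. Integration by parts shows that it equals
\[
\frac1{\Pi(m-1)}\int\Pi(\theta)(\chi_\lambda N\,ds_r)\,r^{-m}dr .
\]
The term in which $\chi_\lambda$ is not differentiated converges to the right side of \eqref{flat}. The sum of the other terms is supported in a half-annulus, and it vanishes to order $m$ at $r=0$ by evenness. After dilation its integral converges to the corresponding integral for $P$. This is the finite part of $\int_P\chi_1\,dA$, since $\mu=0$ on $P$. Adding the two limits proves \eqref{flat}.

\emph{Conclusion.} We take $\omega=1$, omit $r^{2k}$ from $e_\ell$ and $e'$, and integrate over all of $Y$. By \eqref{decay}, each $e_\ell$ and each element of $\cA^m_2$ is $O(R^{-2}(r/R)^m)$. So all the integrals in Lemmas \ref{low}--\ref{slice} converge, and the boundary terms at $r=0$, $r=\infty$ and $|y|=\infty$ vanish.

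The additive constants in those lemmas came from three sources: the boundary $r=r_0$, the factors $r$ and terms in $\cO$, and the region where the jets are not small. All three are now absent. The same proofs therefore give
\[
\cE\le C\|D^{k-1}V\|_2^2,\qquad\int_0^\infty|I(\mu')|\,r^{-m}dr\le\kappa(\delta)\,\cE
\]
for each fixed $\mu'\in\cA^m_3$. Here $C=C(m,n)$, and $\kappa(\delta)\to0$ as $\delta\to0$.

The proof of Lemma \ref{ident} gives an identity between densities, modulo divergences along the slices. The derivative of densities along the flow commutes with the exterior derivative on $\Sigma$. So, after the operators $\Pi_{i+1}$ have been applied, these are divergences of fields in $\cA^{m-1}_2$. By \eqref{decay} they integrate to zero over each slice. Thus
\[
p(\theta)I(\mu)=q(\theta)K_{k-1}+I(\mu')
\]
for a universal $\mu'\in\cA^m_3$. Integrate against $r^{-m}dr$, which replaces $\theta$ by $m-1$. The numbers $p(m-1)$, $\Pi(m-1)$ and $(-1)^kq(m-1)$ are positive. So \eqref{flat} gives
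\[
(-1)^k\big(A(Y)-A(\HH^m)\big)\ge\big(C^{-1}-C\kappa(\delta)\big)\,\cE .
\]
Finally $|B|\le C(|S|+|V|+|DV|)$, so $|B|^m\le Ce_{k+1}$. Choosing $\delta$ small completes the proof. \qed

\section{Final Remarks}\label{final}
For surfaces in $\HH^3$, Bishop's theorem needs no assumption on $B$. In higher dimensions some flatness hypothesis is needed in Theorem \ref{main}, at least if singularities are allowed. Consider the geodesic cone in $\HH^5$ over the suspension of the Clifford torus. It is stationary, and the area of its intersection with a ball about the vertex is a constant multiple of that of $\HH^4$. So it satisfies \eqref{GW}, although its boundary is not a manifold.

The Einstein equation entered Theorem \ref{main} only through the evenness of the expansions of $g_r$ and $\Upsilon$. The equivalence of (1) and (2) therefore holds for a given $r$ in any asymptotically hyperbolic space satisfying \eqref{FG}.

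The constant $\delta$ in Theorem \ref{rigid} is not explicit. We do not know whether $A(Y)\ge4\pi^2/3$ for every minimal hypersurface of $\HH^5$ with smooth boundary whose principal curvatures lie in $[-1,1]$.

\begin{thebibliography}{99}
\bibitem{Al} P. Albin, \emph{Renormalizing curvature integrals on Poincar\'e-Einstein manifolds}, Adv. Math. 221 (2009).
\bibitem{AM} S. Alexakis and R. Mazzeo, \emph{Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds}, Comm. Math. Phys. 297 (2010).
\bibitem{AM2} S. Alexakis and R. Mazzeo, \emph{Complete Willmore surfaces in $\HH^3$ with bounded energy: boundary regularity and bubbling}, arXiv:1204.4955.
\bibitem{AAB} G. Anastasiou, I. J. Araya, P. Bueno, J. Moreno, R. Olea and A. Vilar Lopez, \emph{Higher-dimensional Willmore energy as holographic entanglement entropy}, JHEP 01 (2025), 081.
\bibitem{An} M. T. Anderson, \emph{$L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds}, Math. Res. Lett. 8 (2001).
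\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces}, Springer, 1976.
\bibitem{Bi} C. J. Bishop, \emph{Weil-Petersson curves, $\beta$-numbers, and minimal surfaces}, Ann. of Math. 202 (2025).
\bibitem{CGKTW} J. S. Case, C. R. Graham, T.-M. Kuo, A. J. Tyrrell and A. Waldron, \emph{A Gauss-Bonnet formula for the renormalized area of minimal submanifolds of Poincar\'e-Einstein manifolds}, arXiv:2403.16710.
\bibitem{CKLTY} J. S. Case, A. Khaitan, Y.-J. Lin, A. J. Tyrrell and W. Yuan, \emph{Local and global conformal invariants of submanifolds}, arXiv:2604.08372.
\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).
\bibitem{Gr} C. R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, arXiv:math/9909042.
\bibitem{GR} C. R. Graham and N. Reichert, \emph{Higher-dimensional Willmore energies via minimal submanifold asymptotics}, Asian J. Math. 24 (2020).
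\bibitem{GW} C. R. Graham and E. Witten, \emph{Conformal anomaly of submanifold observables in AdS/CFT correspondence}, Nuclear Phys. B 546 (1999).
\bibitem{HJ} Q. Han and X. Jiang, \emph{Boundary regularity of minimal graphs in the hyperbolic space}, arXiv:1412.7608.
\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space}, Invent. Math. 88 (1987).
\bibitem{Lin} F.-H. Lin, \emph{On the Dirichlet problem for minimal graphs in hyperbolic space}, Invent. Math. 96 (1989); erratum, 187 (2012).
\bibitem{MK} J. Marx-Kuo, \emph{Variations of renormalized volume for minimal submanifolds of Poincar\'e-Einstein manifolds}, arXiv:2111.04294.
\bibitem{Me} M. Mezei, \emph{Entanglement entropy across a deformed sphere}, Phys. Rev. D 91 (2015).
\bibitem{dO} G. de Oliveira, \emph{Compactification of minimal submanifolds of hyperbolic space}, Comm. Anal. Geom. 1 (1993).
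\bibitem{PT} \'A. P\'ampano and A. J. Tyrrell, \emph{Renormalized area of catenoids in the hyperbolic space}, arXiv:2607.11365.
\bibitem{RT} S. Ryu and T. Takayanagi, \emph{Aspects of holographic entanglement entropy}, JHEP 08 (2006), 045.
\bibitem{Ty} A. J. Tyrrell, \emph{Renormalized area for minimal hypersurfaces of 5D Poincar\'e-Einstein spaces}, arXiv:2204.06663.
\end{thebibliography}
\end{document}
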